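\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbf X}\newcommand{\Y}{\mathbf Y}\newcommand{\Z}{\mathbf Z}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}\newcommand{\z}{\mathbf z}
\newcommand{\kk}{\mathbf k}\newcommand{\bS}{\mathbf S}\newcommand{\V}{\mathbf V}
\newcommand{\cW}{\mathcal W}\newcommand{\cF}{\mathcal F}\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}\newcommand{\fh}{\mathfrak h}\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\Lip}{Lip}

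\begin{document}

\title[$L^p$ solvability for parabolic DKP operators]{A geometric characterization of $L^p$ solvability for parabolic operators with Dahlberg--Kenig--Pipher coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a space-time open set with interior corkscrews and time-backward Ahlfors--David regular boundary. Let $L=\partial_t-\dv A\nabla$, where $A$ is real and elliptic, possibly non-symmetric, and satisfies the $L^2$ Carleson condition of Dahlberg, Kenig and Pipher. We prove that the Dirichlet problem for $L$ is solvable in some $L^p$, $p<\infty$, if and only if $\partial\Omega$ is parabolic uniformly rectifiable and $\Omega$ satisfies a parabolic weak local John condition. The characterization is new for the heat equation, the necessity of uniform rectifiability is new even for Lip(1,1/2) graphs, and the exponent $2$ in the Carleson condition is optimal.
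\end{abstract}

\maketitle

\section{Introduction}

In this paper we identify the rough space-time domains in which the Dirichlet problem for
\[
L=\partial_t-\dv A(X,t)\nabla
\]
can be solved with data in $L^p$, for some finite $p$. The coefficients belong to the Dahlberg--Kenig--Pipher (DKP) class, and the answer is the same for every operator in that class.

Let us recall the background. Dahlberg \cite{Da} proved that harmonic measure in a Lipschitz domain is an $A_\infty$ weight. Kaufman and Wu \cite{KW} showed that the analogue for caloric measure fails above a Lip(1,1/2) graph. Lewis and Murray \cite{LM} recovered it for \emph{regular} graphs, those with a half-order time derivative in BMO, and Bortz, Hofmann, Martell and Nystr\"om \cite{BHMN1} proved that regularity is necessary.

The theorem of \cite{BHMN1} has since been extended in two directions. For the heat equation, $L^p$ solvability forces a time-symmetric Ahlfors--David regular (ADR) boundary to be parabolic uniformly rectifiable \cite{BHMN2}, and so do Carleson measure estimates for bounded solutions \cite{BHHW}. For graphs, Bortz, Ferris, Hidalgo-Palencia and Hofmann \cite{BFHH} allow coefficients satisfying an $L^1$ Carleson condition, provided that $A$ is symmetric or that solvability holds for both $L$ and $L^*$. They pose the case of the natural $L^2$ condition as an open problem. Our first theorem settles it, with no symmetry, no hypothesis on $L^*$, and no graph structure. Definitions are in Section \ref{s:prelim}.

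\begin{theorem}\label{t:main}
Let $n\ge2$. Let $\Omega\subset\R^{n+1}$ be an open set with interior corkscrews whose boundary $\Sigma$ is time-backward ADR, and let $A$ satisfy the DKP condition \eqref{dkp}. If the $L^p$ Dirichlet problem for $L$ is solvable for some $p<\infty$, then $\Sigma$ is parabolic uniformly rectifiable.
\end{theorem}

For the Laplacian, uniform rectifiability is necessary \cite{HLMN} but not sufficient. Azzam, Hofmann, Martell, Mourgoglou and Tolsa \cite{AHMMT} showed that the missing ingredient is a weak form of connectivity. We obtain the corresponding parabolic characterization.

\begin{theorem}\label{t:char}
For $\Omega$ and $A$ as in Theorem \ref{t:main}, the following are equivalent.
\begin{enumerate}
\item[(i)] The $L^p$ Dirichlet problem for $L$ is solvable for some $p<\infty$.
\item[(ii)] The parabolic measure of $L$ is in weak-$A_\infty$.
\item[(iii)] $\Sigma$ is parabolic uniformly rectifiable, and $\Omega$ satisfies the parabolic weak local John condition.
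\end{enumerate}
\end{theorem}

A Lip(1,1/2) graph domain satisfies the weak local John condition in both time directions, so we deduce the following.

\begin{corollary}
Let $\Omega$ be the region above a Lip(1,1/2) graph, and let $A$ satisfy \eqref{dkp}. Then $L^p$ solvability for $L$ (for some $p<\infty$), the same property for $L^*$, and regularity of the graph are equivalent.
\end{corollary}

The exponent in \eqref{dkp} cannot be raised.

\begin{proposition}\label{p:sharp}
There are a non-regular Lip(1,1/2) graph domain and a scalar elliptic matrix $A$ for which (i) holds, and for which \eqref{dkp} holds with $\alpha^q$ in place of $\alpha^2$ for every $q>2$.
\end{proposition}

Some remarks are in order. In the elliptic theory, the necessity of uniform rectifiability was proved for DKP operators in uniform domains \cite{HMMTZ}, and without connectivity under an $L^1$ condition \cite{AGMT}. The corkscrew condition cannot be dropped from Theorem \ref{t:main} \cite[Appendix A]{AHMMT}. The time-directed part of the ADR hypothesis enters only through Lemma \ref{l:basic}(a). It may therefore be replaced by any condition that yields this estimate, such as the backward capacity density condition for the heat equation (see \cite{HHK}). Our constants depend only on those in the hypotheses, but in Theorem \ref{t:main} they come from compactness and are not effective.

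The proofs in \cite{BHMN1,BFHH} rest on a square function estimate for second derivatives of the Green function, which is not known for DKP operators. We avoid it. If Theorem \ref{t:main} fails, then among the blow-ups of counterexamples there is a half-space solution with the largest conormal flux. Near this extremal we study the domain above the Lipschitz envelope of $\Sigma$, with small slope $\theta$. A maximum principle shows that its boundary flux can exceed the extremal value by a factor $1+\theta^{3/2}$ only where the counterexample breaks down. A one-sided bound for a martingale controls its variance, and a first-order identity converts this variance into a square function estimate for the envelope. The estimate is so small that the envelope must follow $\Sigma$, which gives a contradiction. The necessity of the weak local John condition is proved by following the diffusion associated with $L$. This takes the place of the monotonicity formula used in \cite{AHMMT}.

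Several ingredients have precedents. Compactness was applied to DKP operators in \cite{HMMTZ}. Envelopes by cones go back to \cite{DJ}, and cones of monotonicity to Caffarelli \cite{CS}. Section \ref{s:sq} is related to the linearization of Riesz transforms on flat graphs in \cite{T,Ho}. Lemma \ref{l:equiv} is a version of the criterion of \cite{BL,GH}. Lemma \ref{l:log} uses Moser's logarithmic test function to compare a solution with a smooth distance, in the spirit of \cite{FLM}.

Sections \ref{s:prelim} and \ref{s:bdry} contain definitions and basic estimates. Section \ref{s:setup} constructs the extremal and the envelope, Section \ref{s:sq} proves the square function estimate, and Section \ref{s:proof} completes the proof of Theorem \ref{t:main}. Theorem \ref{t:char} is proved in Section \ref{s:char}, and Proposition \ref{p:sharp} in the appendix.

\section{Preliminaries}\label{s:prelim}

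\subsection{Notation}
Put $d=n+1$. We write $\X=(X,t)=(x_0,\x)\in\R^{n+1}$, with $\x=(x,t)=\pi\X\in\R^n$. In both spaces, distances, balls $B(\cdot,r)$ and the word \emph{Lipschitz} refer to the norm $\|(X,t)\|=\max(|X|,|t|^{1/2})$. Dilations are $r\X=(rX,r^2t)$. The gradient $\nabla$ is spatial, and $\partial^k$ is any derivative of parabolic order $k$, with $\partial_t$ counting twice. Given $\psi:\R^n\to\R$, we set $\Psi(\x)=(\psi(\x),\x)$ and $D=\{x_0>\psi(\x)\}$.

For a closed set $\Sigma$, let $\delta=\dist(\cdot,\Sigma)$ and $\Delta(\X,r)=\Sigma\cap B(\X,r)$. Let $\sigma$ be $d$-dimensional parabolic Hausdorff measure on $\Sigma$. The Hardy--Littlewood maximal operator is $\cM$.

\subsection{Geometric conditions}
The set $\Sigma$ is \emph{ADR} if $\sigma(\Delta(\xi,r))\approx r^d$ for all $\xi\in\Sigma$ and $r>0$. It is \emph{time-backward ADR} if, in addition, $\sigma(\Delta(\xi,r)\cap\{t<t(\xi)\})\gtrsim r^d$. The set $\Omega$ has \emph{interior corkscrews} if each $\Omega\cap B(\xi,r)$, $\xi\in\partial\Omega$, contains a ball of radius comparable to $r$. Put
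\[
\beta(\xi,r)^2=\inf_\Pi\, r^{-d-2}\int_{\Delta(\xi,r)}\dist(\cdot,\Pi)^2\,d\sigma ,
\]
where $\Pi$ runs over the hyperplanes parallel to the $t$ axis. An ADR set is \emph{parabolic uniformly rectifiable} if $\beta^2\,d\sigma\,dr/r$ is a Carleson measure. For Lipschitz $\psi$, let $\beta_\psi(\x,r)^2=\inf_l r^{-d-2}\int_{B(\x,r)}|\psi(\y)-l(y)|^2d\y$, with $l$ affine. The graph is parabolic uniformly rectifiable if and only if $\beta_\psi^2\,d\x\,dr/r$ is a Carleson measure, and if and only if $\psi$ is regular (see \cite[Section 2]{BHMN1}).

A point $\xi\in\Sigma$ is \emph{$K$-accessible} from $\X\in\Omega$ if there is a curve $\Y(s)=(Y(s),t(\xi)+s^2)$, $0\le s\le S$, from $\xi$ to $\X$, with $|Y'|\le K$ and $\delta(\Y(s))\ge s/K$. These points form a closed set. The \emph{parabolic weak local John condition} asks that, for some $K>1$ and every $\X\in\Omega$, this set have measure at least $\delta(\X)^d/K$.

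\subsection{The coefficients}
The matrix $A$ is real, with $|A|\le\Lambda$ and $AX\cdot X\ge\Lambda^{-1}|X|^2$. We set $A=I$ outside $\Omega$. For $\X\notin\Sigma$, let $\alpha(\X)$ be the $L^2$ mean oscillation of $A$ on $B(\X,\delta(\X)/2)$. The \emph{DKP condition} is
\begin{equation}\label{dkp}
\int_{B(\xi,r)}\frac{\alpha^2}{\delta}\,d\X\le Cr^d,\qquad \xi\in\Sigma,\ r>0 .
\end{equation}
This is the weak form of the condition, as in \cite{DLM}. It follows from the usual forms, in which $\alpha$ is the pointwise oscillation or the supremum of $\delta|\nabla A|+\delta^2|\partial_tA|$ on the same ball. We also put $\fa(\xi,r)^2=r^{-n-2}\int_{B(\xi,r)}\alpha^2$. By Fubini's theorem, \eqref{dkp} makes $\fa^2\,d\sigma\,dr/r$ a Carleson measure.

Gluing averages of $A$ with a fine Whitney partition of unity gives a smooth elliptic matrix $\tilde A$ off $\Sigma$ such that, for $B=B(\X,\delta(\X)/10)$ and $k\ge1$,
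\begin{equation}\label{smooth}
\Big(\frac1{|B|}\int_B|A-\tilde A|^2\Big)^{1/2}+\sup_B\delta^k|\partial^k\tilde A|\lesssim_k\alpha(\X).
\end{equation}
Given $\psi$, let $\osc(\x,r)$ be the $L^2$ mean oscillation of $A$ on $D\cap B(\Psi(\x),r)$.

\begin{lemma}\label{l:poinc}
Let $\psi$ be $1$-Lipschitz and $\Z=\Psi(\x)$. If $D\cap B(\Z,10r)$ misses $\Sigma$ and $\delta(\Z)\lesssim r$, then $\osc(\x,r)^2\lesssim r^{-n-2}\int_{B(\Z,Cr)}\alpha^2$.
\end{lemma}

\begin{proof}
By \eqref{smooth} we may replace $A$ by $\tilde A$. In the region $\{\y\in B(\x,r),\ \psi(\y)<y_0<z_0+3r\}$ we have $y_0-\psi(\y)\lesssim\delta$. Hardy's inequality on vertical segments bounds the $L^2$ norm of $\tilde A-c$ over this region by that of $\delta\,\partial_0\tilde A$, plus that of $\tilde A-c$ over the box where $y_0>z_0+2r$. In this box $\delta\gtrsim r$, so Poincar\'e's inequality and \eqref{smooth} finish the proof.
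\end{proof}

\subsection{Dyadic cubes}
An ADR set carries dyadic cubes $Q$ with small boundaries, of side $\ell(Q)\in2^{\mathbb Z}$, such that $\Delta(\xi_Q,a\ell(Q))\subset Q$ and $\operatorname{diam}Q\le\ell(Q)$. Here $a\le1/4$ is fixed \cite{Ch}. Put $\beta(Q)=\beta(\xi_Q,2\ell(Q))$ and $\fa(Q)=\fa(\xi_Q,2\ell(Q))$. A family of cubes \emph{packs} if its members inside any $Q$ have total measure $\lesssim\sigma(Q)$. We use the John--Nirenberg lemma \cite[Lemma IV.1.12]{DS}: if $b\ge0$ and, for every $Q$,
\[
\sigma\Big\{\xi\in Q:\sum_{\xi\in Q'\subset Q}b(Q')\le N\Big\}\ge c\,\sigma(Q),
\]
then $\sum_{Q'\subset Q}b(Q')\sigma(Q')\lesssim_{N,c}\sigma(Q)$ for every $Q$.

\subsection{Convention concerning constants}
Implicit constants depend only on $n$, $\Lambda$, the constants in the hypotheses, and parameters that have already been fixed.

\section{Boundary estimates}\label{s:bdry}

The DKP condition is not used in this section. The fundamental solution $\Gamma(\X,\Y)$ of $L$ obeys two-sided Gaussian bounds \cite{Ar}. It is the transition density of a continuous strong Markov process $\X_s=(X_s,t-s)$, along which solutions are local martingales, and
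\begin{equation}\label{gauss}
\mathbb P\Big(\sup_{s\le r^2}|X_s-X_0|>Kr\Big)\lesssim e^{-cK^2}
\end{equation}
(see \cite{St}). Let $T$ be the exit time from $\Omega$. The parabolic measure $\omega^\X$ is the law of $\X_T$. The Green function is $G(\X,\cdot)=\Gamma(\X,\cdot)-\int\Gamma(\xi,\cdot)\,d\omega^\X(\xi)$ in $\Omega$, extended by zero. It is a non-negative adjoint solution off $\Sigma\cup\{\X\}$.

The \emph{$L^p$ Dirichlet problem is solvable} if $\|N u_f\|_{L^p(\sigma)}\lesssim\|f\|_{L^p(\sigma)}$ for $f\in C_c(\Sigma)$. Here $u_f(\X)=\int f\,d\omega^\X$, and $Nu(\xi)$ is the supremum of $|u|$ over the cone $\{\X\in\Omega:\|\X-\xi\|<2\delta(\X)\}$. The \emph{weak-$A_\infty$} property means that, for some $\vartheta>0$,
\[
\omega^\X(E)\lesssim(\sigma(E)/r^d)^\vartheta\,\omega^\X(\Delta(\xi,2r)),\qquad E\subset\Delta(\xi,r),\ \X\in\Omega\setminus B(\xi,4r).
\]

\begin{lemma}\label{l:basic}
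Let $\X\in\Omega$, $\xi\in\Sigma$ and $r>0$.
\begin{enumerate}
\item[(a)] $\mathbb P^\X\big(\sup_{s\le T}\|\X_s-\X\|\ge K\delta(\X)\big)\lesssim K^{-c}$.
\item[(b)] The process meets $\overline B(\xi,r)$ by time $T$ with probability $\lesssim\omega^\X(\Delta(\xi,Cr))$.
\item[(c)] If $\X\notin B(\xi,4r)$, then
$\omega^\X(\Delta(\xi,r/2))\lesssim r^n\sup_{B(\xi,r)}G(\X,\cdot)\lesssim\omega^\X(\Delta(\xi,Cr))$.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard, and we recall the reasons. Let $r\ge\delta(\X)$. Time-backward ADR gives a compact $E\subset\Delta(\X,Cr)$ with $\sigma(E)\gtrsim r^d$, lying at times at most $t(\X)-r^2$. The continuous potential $\int_E\Gamma(\cdot,\xi)\,d\sigma(\xi)$ is $\lesssim r$ everywhere, $\gtrsim r$ at $\X$, and $\lesssim K^{-n}r$ off $B(\X,Kr)$. By optional stopping, for large $K$ the process meets $E$ before leaving $B(\X,Kr)$ with probability $\gtrsim1$. Iteration gives (a), and (a) with the strong Markov property gives (b).

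For the upper bound in (c), stop the process on $\partial B(\xi,2r)$, and use (b) and $G\le\Gamma\lesssim r^{-n}$. For the lower bound, note that in $B(\xi,r)$ the function $G(\X,\cdot)$ is a bounded non-negative adjoint subsolution with $L^*G=-\omega^\X$. Test with a cutoff and apply Caccioppoli's inequality.
\end{proof}

Consider two further conditions. The first is that, for some $\vartheta\in(0,1)$,
\begin{equation}\label{A}
\omega^\X(E)\lesssim\big(\sigma(E)/\delta(\X)^d\big)^\vartheta,\qquad \X\in\Omega,\ E\subset\Sigma .
\end{equation}
The second is that, for some $K$ and $c_0>0$ and all $\X\in\Omega$,
\begin{equation}\label{Astar}
\sigma\big(E\cap B(\X,K\delta(\X))\big)\le c_0\delta(\X)^d\quad\Longrightarrow\quad\omega^\X(E)\le1-c_0 .
\end{equation}

\begin{lemma}\label{l:equiv}
Each of (i) and (ii) implies \eqref{A}, and \eqref{Astar} implies both (i) and (ii).
\end{lemma}

\begin{proof}
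The point $\X$ lies in the cones of all points of a surface ball of radius $\delta(\X)$, so (i) implies \eqref{A}. To deduce \eqref{A} from (ii), cover $\Sigma$ by surface balls of radius $\delta(\X)/4$ whose doubles have bounded overlap.

Assume \eqref{Astar}. For $E\subset\Sigma$ define the continuous function
\[
m_E(\X)=\sup_{r\ge\delta(\X)}r^{-d}\int_E\big(3-\|\X-\xi\|/r\big)_+\,d\sigma(\xi).
\]
Suppose $m_E(\Y)=\lambda$, and let $O=\{\cM1_E>N\lambda\}$ with $N$ large. The weak type $(1,1)$ inequality gives $\sigma(O\cap B(\Y,K\delta(\Y)))\lesssim\delta(\Y)^d/N$, so $\omega^\Y(O)\le1-c_0$. If instead $m_E(\Y')\ge N^2\lambda$, then $O$ contains $\Delta(\Y',K_1\delta(\Y'))$, where $K_1\to\infty$ with $N$. Thus $\omega^{\Y'}(O)\ge1-c_0/2$ by Lemma \ref{l:basic}(a). It follows that the process started at $\Y$ reaches $\{m_E\ge N^2\lambda\}$ before time $T$ with probability at most $(1-c_0)/(1-c_0/2)<1$.

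If $E$ is relatively open, then $m_E\gtrsim1$ near the end of any path that exits in $E$. Iteration, followed by outer regularity, gives
\[
\omega^\X(E)\lesssim m_E(\X)^\vartheta\quad\text{for every Borel set }E .
\]
In the cone at $\xi$ we have $m_E\lesssim\cM1_E(\xi)$. Integrating over the level sets of $|f|$ gives $Nu_f\lesssim\cM(|f|^q)^{1/q}$ for $q>1/\vartheta$, and hence (i). For (ii), cover $\Delta(\xi,r)$ by boundedly many balls $B(\xi',cr)$ centered in it. On $\partial B(\xi',2cr)$ we have $m_{E\cap B(\xi',cr)}\lesssim\sigma(E)/r^d$. Stop the process there and apply Lemma \ref{l:basic}(b).
\end{proof}

\section{Preliminary arguments for the proof of Theorem \ref{t:main}}\label{s:setup}

\subsection{Reduction to a local statement}
Fix $n$, $\Lambda$, an ADR constant, and $M\ge1$. A \emph{configuration of radius $R$ and error $\eps$} consists of an ADR set $\Sigma\ni0$, an elliptic matrix $A$, a Borel function $\fh:\Delta(0,R)\to[0,\infty]$, and a function $u\ge0$ on $B(0,2R)$. We require that $u=0$ on $\Sigma$, that $Lu=0$ off $\Sigma$, and that for $\xi\in\Delta(0,R)$,
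\begin{equation}\label{config}
\frac rM\le\sup_{B(\xi,r)}u\le Mr\quad(\fh(\xi)<r<R),\qquad
\int_{\fh(\xi)<r<R}\fa(\xi,r)^2\frac{dr}r\le\eps .
\end{equation}
Put $J(\xi,r)=\int_{\fh(\xi)<s<r}\beta(\xi,s)^2\,ds/s$.

\begin{proposition}\label{p:local}
There is $\eps>0$ such that every configuration of radius $R$ and error $\eps$ satisfies
$\sigma\{\xi\in\Delta(0,R):J(\xi,R)\le1/\eps\}\ge\eps R^d$.
\end{proposition}

Let us show that this proposition and \eqref{A} imply parabolic uniform rectifiability. By Lemma \ref{l:equiv}, Theorem \ref{t:main} will follow.

Fix a cube $Q_0$, with $\ell(Q_0)=1$ by scaling. The corkscrew condition and Lemma \ref{l:basic}(a) give $\X_0\in\Omega$ with $\delta(\X_0)\approx1$ such that $\omega=\omega^{\X_0}$ satisfies $\omega(Q_0)\ge1/2$. Let $F$ be the set of $\xi\in Q_0$ for which
\[
M_1^{-1}r^d\le\omega(\Delta(\xi,r))\le M_1r^d\quad(0<r\le1),\qquad\sum_{\xi\in Q\subset Q_0}\fa(Q)^2\le M_1 .
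\]
By Vitali's lemma, the first inequality fails on a set of $\omega$-measure $\lesssim1/M_1$. The other two fail on a set of $\sigma$-measure $\lesssim1/M_1$. Fixing $M_1$ large and using \eqref{A} twice, we get $\omega(F)\ge1/4$ and then $\sigma(F)\gtrsim1$. By Lemma \ref{l:basic}(c), $u=G(\X_0,\cdot)$ satisfies $\sup_{B(\xi,r)}u\approx r$ for $\xi\in F$ and $r\le r_0\approx1$. After reversing time, $u$ solves a forward equation, while $\alpha$ and $\beta$ are unchanged.

Let $\bS$ consist of the cubes $Q\subset Q_0$ that meet $F$ and have $\ell(Q)\le r_0/4$. Given $\eps'>0$, split $\bS$ into at most $1+M_1/\eps'$ layers
\[
\bS_i=\Big\{Q\in\bS:\ i\eps'\le\sum_{Q\subset Q'\subset Q_0}\fa(Q')^2<(i+1)\eps'\Big\}.
\]
Fix $Q\in\bS_i$. For $\xi\in Q$ let $\fh(\xi)=2\inf\{\ell(Q'):\xi\in Q'\subset Q,\ Q'\in\bS_i\}$. The cubes $Q'$ occurring here are consecutive, and the sum of $\fa(Q')^2$ over those below $Q$ is at most $\eps'$. Also $\dist(\xi,F)\le\fh(\xi)/2$. So we have a configuration centered at $\xi_Q$, of radius $a\ell(Q)$ and error $C\eps'$, with $M$ independent of $\eps'$.

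Choose $\eps'$ so that Proposition \ref{p:local} applies. It verifies the hypothesis of the John--Nirenberg lemma for $b=\beta^21_{\bS_i}$ and $Q\in\bS_i$. For any other $Q$, pass to the maximal cubes of $\bS_i$ inside $Q$. Summing over the layers gives $\sum_{Q\in\bS}\beta(Q)^2\sigma(Q)\lesssim1$. Hence $\sum_{\xi\in Q\subset Q_0}\beta(Q)^2\lesssim1$ on half of $F$. Since $Q_0$ was arbitrary, the John--Nirenberg lemma now gives the Carleson condition for $\beta$.

\subsection{Limits of counterexamples}
From here to the end of Section \ref{s:proof}, we suppose that Proposition \ref{p:local} is false. Call a configuration \emph{$N$-bad} if its radius is at least $N$, its error is at most $1/N$, and
\[
\sigma\{\xi\in\Delta(0,N):J(\xi,1)\le N\}\le1/N .
\]
A \emph{bad sequence} consists of $N_j$-bad configurations with $N_j\to\infty$. Bad sequences exist: rescale a counterexample with error $\eps$ to radius $\eps^{-1/(2d)}$, and use $\beta\lesssim1$. The same bound on $\beta$ shows that $\fh\to0$ locally in measure along any bad sequence.

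A \emph{model} is a triple $(S,U,A)$ with the following properties. The set $S$ is ADR and contains $0$. The elliptic matrix $A$ is locally constant off $S$. The function $U\ge0$ is continuous on $\R^{n+1}$, solves $LU=0$ off $S$, and satisfies $\sup_{B(\xi,r)}U\approx r$ for $\xi\in S$ and $r>0$. Convergence means that $\dist(\cdot,S)$ and $U$ converge locally uniformly, and that $A$ converges in $L^2_{\rm loc}$. A family of models is \emph{invariant} if it is closed under the rescalings
\[
\big(r^{-1}(S-\xi),\ r^{-1}U(\xi+r\,\cdot),\ A(\xi+r\,\cdot)\big),\qquad\xi\in S,\ r>0 .
\]

\begin{lemma}\label{l:W}
Every bad sequence has a subsequence converging to a model. The family $\cW$ of all such limits is compact and invariant.
\end{lemma}

\begin{proof}
Along a subsequence, $\Sigma_j$ converges to an ADR set $S$, which is Lebesgue null. Since $\fh_j\to0$ in measure, every point of $S$ is a limit of points $\xi_j\in\Sigma_j$ with $\fh_j(\xi_j)\to0$. Thus \eqref{config} gives $u_j\le M\delta_j+o(1)$ locally uniformly, and $\alpha_j\to0$ in $L^2_{\rm loc}$. By \eqref{smooth}, a subsequence of $A_j$ converges to a matrix that is locally constant off $S$. Interior H\"older and energy estimates give a limit $U$, which solves the equation off $S$ and inherits the bounds in \eqref{config}. A bad sequence remains bad after rescaling by a fixed factor about a bounded sequence of points $\xi_j\in\Sigma_j$. This gives invariance, and a diagonal argument gives compactness.
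\end{proof}

A model is \emph{flat} if $U=s\,X\cdot\nu$ on $\{X\cdot\nu>0\}$ for some unit vector $\nu$ and some $s>0$. Then $A$ equals a constant $A_0$ on this half-space, and the \emph{flux} of the model is $sA_0\nu\cdot\nu$. Off $S$ the function $U$ is smooth and non-negative, so it cannot grow linearly from a zero. In particular, the plane $\{X\cdot\nu=0\}$ lies in $S$.

\begin{lemma}\label{l:flat}
Let $\mathcal Z$ be a non-empty compact invariant family of models.
\begin{enumerate}
\item[(a)] Suppose a member of $\mathcal Z$ satisfies $U\ge s\,X\cdot\nu$ and $A=A_0$ on $H=\{X\cdot\nu>0,\ t<0\}$, with $s>0$. Then $\mathcal Z$ has a flat member of flux at least $sA_0\nu\cdot\nu$.
\item[(b)] $\mathcal Z$ has a flat member.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Keeping $\nu$ and $A_0$ fixed, choose such a member with the largest possible $s$. The function $U-sX\cdot\nu$ is a non-negative solution in $H$. If it is positive somewhere, Hopf's lemma bounds it below by $cX\cdot\nu$ in $H$ near the origin. A blow-up at the origin then contradicts the choice of $s$. So $U=sX\cdot\nu$ in $H$. The point with $X=0$ and $t=-1$ belongs to $S$, and a blow-up there is flat.

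(b) Take any member. An ADR set is not contained in a time slice, so there are a point $\Y$ with $U(\Y)>0$ and a point of $S$ at a later time. Let $(X(t),t)$ be the segment joining them. Choose $\rho$ so that $U>0$ on $\overline B(\Y,\rho)$. Let $t_1>t(\Y)$ be the first time at which the tube $\{|X-X(t)|\le\rho\}$ contains a zero $\Z$ of $U$. Between the times $t(\Y)$ and $t_1$, the matrix $A$ is constant in the tube. Comparison with a subsolution gives there
\[
U\ge c\,e^{-K_2t}\big(e^{-K_1|X-X(t)|^2}-e^{-K_1\rho^2}\big),\qquad K_2\gg K_1\gg1 .
\]
Hence $\Z$ lies on the lateral boundary of the tube, and $U$ grows linearly from $\Z$. So $\Z\in S$, and any blow-up at $\Z$ satisfies the hypothesis of (a).
\end{proof}

By compactness, the flat members of $\cW$ have a \emph{largest flux} $\lambda^*>0$. Implicit constants may now depend on $M$ and $\lambda^*$.

\subsection{A maximum principle for the flux}
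Let $\psi$ be $\theta$-Lipschitz, with $\theta\le1$. Let $v\ge0$ be continuous, with $Lv=0$ in $D$ and $v=0$ off $D$. Then $v$ is a subsolution, and the identity
\begin{equation}\label{riesz}
\int\phi\circ\Psi\,d\mu_v=\int\big(v\,\partial_t\phi-A\nabla v\cdot\nabla\phi\big)\,d\X,\qquad\phi\in C_c^\infty,
\end{equation}
defines a non-negative measure $\mu_v$ on $\R^n$. The same definition applies locally. By Caccioppoli's inequality, $\mu_v(B(\x,r))\lesssim r^n\sup_{B(\Psi(\x),4r)}v$. Moreover, $\mu_v$ converges weakly when $\psi$ and $v$ converge locally uniformly and $A$ converges in $L^2_{\rm loc}$.

An \emph{apex} of $\x$ in a set $S$ is a point $\xi\in S$ with $\xi_0=\psi(\x)+\theta\|\x-\pi\xi\|$.

\begin{lemma}\label{l:max}
Let $\theta\le\theta_0(n,\Lambda)$ and $(S,U,A)\in\cW$. Suppose that $D$ misses $S$, and that $v$ is as above with $v\le U$. If every point of a closed cube $P\subset\R^n$ has an apex in $S$, then $\mu_v(P)\le\lambda^*\sqrt{1+\theta^2}\,|P|$.
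\end{lemma}

\begin{proof}
In $D$ the matrix $A$ is a constant $A_0$. Let $W\ge0$ be a continuous subsolution for $A_0$ that vanishes off $D$, and let $\Y\in\partial D$. In $B(\Y,R)$, $W$ vanishes below the plane $x_0=y_0-\theta R$. Comparison in a half-cylinder gives $\sup_{B(\Y,\theta_0R)}W\le C\theta_0\sup_{B(\Y,R)}W$. For small $\theta_0$, iteration yields
\begin{equation}\label{decay}
\sup_{B(\Y,r)}W\lesssim(r/R)^{3/4}\sup_{B(\Y,R)}W,\qquad r\le R .
\end{equation}
Since $v\lesssim\|\X\|$, this and interior estimates show that the H\"older seminorm of $v$ of order $3/4$ in $B(0,R)$ is $O(R^{1/4})$ as $R\to\infty$.

Suppose $z_0\ge\theta\|\z\|$. Then $D+\Z\subset D$, so $W=(v-v(\cdot+\Z))_+$ is a subsolution vanishing off $D$. It is $O(R^{1/4})$ in $B(0,R)$, and \eqref{decay} forces $W=0$. Thus $v\le v(\cdot+\Z)$.

Say that $v$ is \emph{dominated} at $\Y\in\partial D$ if some $(S',U',A')\in\cW$ satisfies $v(\Y+\cdot)\le U'$, and $A'=A_0$ on $D-\Y$. This property passes to rescalings and to limits. If $\x\in P$ has apex $\xi$, then the choice $\Z=\xi-\Psi(\x)$ gives $v(\Psi(\x)+\cdot)\le U(\xi+\cdot)$. So $v$ is dominated at every point of $\Psi(P)$. In particular $\mu_v(B(\x,r))\lesssim r^d$ for $\x\in P$, and $\mu_v$ has a bounded density on $P$.

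Let $\x$ be an interior point of $P$ that is a Lebesgue point of this density, with value $k>0$. Consider the family $\mathcal V$ of models $(\partial D',v',A_0)$ such that $D'$ is a $\theta$-Lipschitz graph domain, $v'=0$ off $D'$, $\mu_{v'}=k\,d\x$, and $v'$ is dominated at every boundary point. The last two properties give $kr\lesssim\sup_{B(\Y,r)}v'\le Mr$ for $\Y\in\partial D'$. So $\mathcal V$ is compact and invariant, and it contains the blow-ups of $v$ at $\Psi(\x)$.

By Lemma \ref{l:flat}(b), $\mathcal V$ has a flat member. Its domain $D'$ is the half-space $\{X\cdot\nu>0\}$, with $\nu_0\ge(1+\theta^2)^{-1/2}$, and by \eqref{riesz} its flux is $k\nu_0$. Domination at the origin and Lemma \ref{l:flat}(a), applied to $\cW$, give $k\nu_0\le\lambda^*$.
\end{proof}

\subsection{The envelope and a sawtooth}
Fix a bad sequence converging to a flat model of flux $\lambda^*$ and slope $s$, rotated so that $\nu=e_0$. We drop the index $j$, and $o(1)$ refers to $j\to\infty$. Let $\theta\le\theta_0$ be a small constant, chosen below and independent of $j$, and put
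\[
\gamma=\theta^{3/2}.
\]
Until Step 2 of Section \ref{s:proof}, implicit constants do not depend on $\theta$.

Let $B_0=B(0,100n)$ and $P_0=[0,1)^n$. There is $\tau=o(1)$ with three properties: $\Sigma\cap\overline{B_0}\subset\{x_0\le\tau\}$; every point of $\{0\}\times\overline{P_0}$ is within $\tau$ of $\Sigma$; and $u\ge s(x_0-2\tau)_+$ on $\overline{B_0}$. Define the envelope
\[
\psi(\x)=\max\Big\{-2\tau,\ \max_{\xi\in\Sigma\cap\overline{B_0}}\big(\xi_0-\theta\|\x-\pi\xi\|\big)\Big\}.
\]
It is $\theta$-Lipschitz, $|\psi|\le2\tau$, and $D\cap B_0$ misses $\Sigma$. Every $\x\in\overline{P_0}$ has an apex $\xi\in\Sigma\cap\overline{B_0}$. Let $\rho(\x)$ be the least value of $\|\x-\pi\xi\|$ over these apexes. Then $\rho\le3\tau/\theta$.

Let $v$ solve $Lv=0$ in $D\cap B_0$, with data $s(x_0-2\tau)_+/\lambda^*$ on the parabolic boundary, and put $v=0$ off $D$. The maximum principle gives $\lambda^*v\le u$. By boundary H\"older estimates and uniqueness, $v\to s(x_0)_+/\lambda^*$. Hence $\mu:=\mu_v$ converges weakly to Lebesgue measure near $\overline{P_0}$.

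For a parabolic dyadic cube $P\subset P_0$ with center $\x_P$, put $\Delta_P=\Delta(\Psi(\x_P),4\ell(P))$. Let $\cF$ be the family of maximal $P$ satisfying at least one of the following rules.
\begin{enumerate}
\item[(S1)] $\mu(P')>(1+\gamma)|P'|$ for some dyadic $P'\subset P$ with $\ell(P')\ge\gamma\ell(P)/4$.
\item[(S2)] $\fh\ge\ell(P)$ on at least half of $\Delta_P$.
\item[(S3)] $\mu(P)<(1-100\gamma)|P|$.
\item[(S4)] $\rho>\ell(P)$ somewhere on $\overline P$.
\end{enumerate}
A cube not contained in a member of $\cF$ is \emph{free}. Each fixed cube is free for large $j$, so the cubes of $\cF$ have side $o(1)$ and free parents. If $P$ is free or $P\in\cF$, then $\rho\le2\ell(P)$ on $\overline P$, and so $\sigma(\Delta_P)\approx|P|$.

Let $h=\sum_{P\in\cF}\ell(P)1_P$. Define $g=\mu(P)/|P|$ on each $P\in\cF$, $g=d\mu/d\x$ on the rest of $P_0$, and $g=1$ off $P_0$. Let $F_0$ be the set of $\x\in P_0$ at distance at least $c_1$ from the complement of $P_0$, and at distance at least $c_1\ell(P)$ from every $P\in\cF$ not containing $\x$. We fix $c_1=c_1(n)$ so that $|F_0|\ge9/10$. With a constant $c_2=c_2(n)\le1/2$, chosen in Step 1 of Section \ref{s:proof}, set
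\[
\fd(\y)=c_2\inf_{\x\in F_0}\big(h(\x)+\|\x-\y\|\big),\qquad\cR=\{(\x,r):\fd(\x)<r<\gamma\}.
\]
Then $\fd$ is $c_2$-Lipschitz, and $h\lesssim\fd$ by the definition of $F_0$. For small $\theta$, every $(\x,r)\in\cR$ has $\dist(\x,F_0)<c_1/2$.

\begin{lemma}\label{l:stop}
For large $j$ the following hold.
\begin{enumerate}
\item[(a)] $|g-1|\lesssim\gamma$, and $\mu=g\,d\x$ on $P_0\setminus\bigcup\cF$. For $P\in\cF$ and Lipschitz $\varphi$,
\[
\Big|\int_P\varphi\,(d\mu-g\,d\x)\Big|\lesssim\gamma\,\ell(P)|P|\Lip(\varphi|_P).
\]
\item[(b)] The cubes of $\cF$ satisfying (S3) have total measure at most $1/50$.
\item[(c)] If $\x\in P_0$ and $r>\fd(\x)$, then $v\lesssim r$ on $B_0\cap B(\Psi(\x),2r)$. Moreover,
\[
\int_{P_0}\int_{\fd(\x)<r<4n}\osc(\x,r)^2\,\frac{dr}r\,d\x=o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Free cubes have density in $[1-100\gamma,1+\gamma]$, and their children have density at most $1+\gamma$. This gives the first two claims of (a), and $g\le1+\gamma$.

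For $P\in\cF$, let $g'$ be the density of $\mu$ averaged over the subcubes of $P$ with side in $[\gamma\ell(P)/2,\gamma\ell(P))$. Replacing $\mu$ by $g'\,d\x$ costs $C\gamma\ell(P)|P|\Lip(\varphi|_P)$. Since the parent of $P$ is free, $g'\le1+\gamma$. Hence $\int_P|g'-g|\le2\int_P(1+\gamma-g)\lesssim\gamma|P|$. As $g'-g$ has mean zero on $P$, (a) follows.

Part (b) is Chebyshev's inequality, because $\int_{P_0}(1+\gamma-g)=1+\gamma-\mu(P_0)\le2\gamma$.

For (c) we may assume $r\le4n$. There is $\x'\in F_0$ with $h(\x')+\|\x-\x'\|<r/c_2$. So $\x'$ lies in a free cube $P$ with $\ell(P)\approx r$. Half of the points $\xi\in\Delta_P$ have $\fh(\xi)<\ell(P)$. For these, \eqref{config} gives the bound on $v$, and Lemma \ref{l:poinc} gives $\osc(\x,r)\lesssim\fa(\xi,r')$ for $r'\in[C\ell(P),2C\ell(P)]$. Average over $\xi$ and $r'$, and sum over the free cubes. The sets $\Delta_P$ of one generation have bounded overlap, so the integral in (c) is at most a constant times the error of the configuration.
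\end{proof}

\section{Square function estimates}\label{s:sq}

On $\R^n$, write $f_r=r^{-d}f(r^{-1}\cdot)$ for kernels, and let $w=(1+\|\cdot\|)^{-d-10}$. Fix an even $p\in C_c^\infty(B(0,1))$ with $p\ge0$ and $\int p=1$. For a function $f$, put
\begin{gather*}
l_{\x,r}(y)=p_r*f(\x)+\nabla(p_r*f)(\x)\cdot(y-x),\\
b_f(\x,r)^2=r^{-2}\int|f(\y)-l_{\x,r}(y)|^2w_r(\y-\x)\,d\y .
\end{gather*}
Then $b_f\lesssim\Lip f$ and $b_f^2\lesssim r^{-2}w_r*|f|^2$. At scale one, the multiplier of $f(\x+\z)-l_{\x,1}(x+z)$ is $O((1+\|\z\|)^2\min(\|\kk\|^2,1))$. So Plancherel's theorem gives
\begin{equation}\label{dor}
\iint b_f^2\,\frac{d\x\,dr}r\lesssim\|f\|_{\dot H}^2:=\int\|\kk\|^2|\hat f(\kk)|^2\,d\kk .
\end{equation}

Since $\hat p\ne0$ near the origin, there is a real even $\zeta$ with $\hat\zeta\in C_c^\infty(\R^n\setminus\{0\})$ and $\int_0^\infty\hat p(r\kk)\hat\zeta(r\kk)\,dr/r=1$ for $\kk\ne0$. Let $\zeta'$ be real and even, with $\hat{\zeta'}\in C_c^\infty(\R^n\setminus\{0\})$ equal to $1$ on the support of $\hat\zeta$. Calder\'on's formula gives $\psi=\psi_1+\psi_2+\psi_3$. Here $\psi_1$ and $\psi_2$ are the integrals
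\[
\iint p_r(\cdot-\y)\,(\zeta_r*\psi)(\y)\,\frac{d\y\,dr}r
\]
over $\cR$ and over $\{r<\gamma,\ r\le\fd(\y)\}$ respectively, and $\psi_3$ is the convolution of $\psi$ with a Schwartz function at scale $\gamma$. We have
\begin{equation}\label{parts}
\begin{gathered}
\|\psi_1\|_{\dot H}^2\lesssim\mathcal E:=\iint_\cR\Big|\frac{\zeta_r*\psi}r\Big|^2\frac{d\x\,dr}r,\\
|\psi_2|\le C_n\theta\,\fd,\qquad\|\psi_3\|_{C^2}=o(1).
\end{gathered}
\end{equation}
The first bound is Plancherel's theorem. The second holds because $|\zeta_r*\psi|\le C_n\theta r$, and only scales $r\le2\fd(\x)$ contribute to $\psi_2(\x)$. The third holds because $|\psi|\le2\tau$.

\begin{proposition}\label{p:sq}
If $\theta$ is small and $j$ is large, then $\mathcal E\lesssim\theta^3$ and $\iint_\cR b_\psi^2\,d\x\,dr/r\lesssim\theta^2$.
\end{proposition}

The proof rests on a pointwise inequality. Put $\osc^*(\x,r)=\sum2^{-k}\osc(\x,2^kr)$, the sum being over $k\ge0$ with $2^kr<4n$.

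\begin{lemma}\label{l:point}
At every $(\x,r)\in\cR$,
\[
\frac{|\zeta_r*\psi|}r\lesssim\theta\,b_\psi+w_r*|\zeta'_r*(g-1)|+\gamma\,\frac{w_r*\fd}r+\osc^*+\,r .
\]
\end{lemma}

\begin{proof}
We test \eqref{riesz} with an adjoint solution for frozen coefficients. Let $l=l_{\x,r}$ be the affine function associated with $\psi$, and let $A_0$ be the mean of $A$ on $D\cap B(\Psi(\x),r)$. Use the coordinates
\[
z_0=(y_0-l(y))/r,\qquad\z=r^{-1}(\y-\x).
\]
In them, $\partial_t+\dv A_0^T\nabla$ becomes $r^{-2}(\partial_t+\dv\mathsf B\nabla)$, where $\mathsf B$ is constant, symmetric and uniformly elliptic. Denote its blocks by $\mathsf B_{00}$, $\mathsf b$, $\mathsf B'$. For $\kk=(k,k_t)\ne0$, the function $e^{-qz_0+i\kk\cdot\z}$ is a null solution when
\[
q=q(\kk)=\mathsf B_{00}^{-1}\Big(i\,\mathsf b\cdot k+\sqrt{\mathsf B_{00}\,\mathsf B'k\cdot k-(\mathsf b\cdot k)^2-i\,\mathsf B_{00}k_t}\Big).
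\]
This root is smooth away from the origin, and $\operatorname{Re}q\approx\|\kk\|$. Let $\chi$ be smooth, equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$. Define
\[
\Phi(z_0,\z)=-\frac{\chi(z_0)}{(2\pi)^n}\int e^{-qz_0+i\kk\cdot\z}\,\frac{\hat\zeta(\kk)}{q}\,d\kk,\qquad\phi(\Y)=r^{-d}\Phi(z_0,\z).
\]
The function $\Phi$ lies in a bounded subset of the Schwartz class of $\R^{n+1}$. It is a null solution for $z_0>-1$, and
\[
\partial_0\Phi(0,\cdot)=\zeta,\qquad\Phi(0,\cdot)=\Phi(0,\cdot)*\zeta' .
\]

Let $\Xi$ be a fixed cutoff supported in $(-1,1)\times P_0$, equal to $1$ on the $c_1/4$-neighborhood of $\Psi(\x)$ for all $\x$ under consideration. By \eqref{riesz},
\begin{equation}\label{ident}
\int(\Xi\phi)\circ\Psi\,d\mu=\int v\,(\partial_t+\dv A_0^T\nabla)(\Xi\phi)-\int(A-A_0)\nabla v\cdot\nabla(\Xi\phi).
\end{equation}

\emph{The right side.} In the first integral, the terms where $\Xi$ is differentiated are $O(r)$, by the decay of $\phi$. The remaining term lives where $\psi(\y)<y_0\le l(y)-r$ and $y_0\ge l(y)-2r$. There $v\lesssim r+\|\y-\x\|$ by Lemma \ref{l:stop}(c). After integrating in $y_0$, this term is at most
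\[
C\int_{\{|\psi-l|>r\}}w_r(\y-\x)\,d\y\lesssim b_\psi^2\lesssim\theta\,b_\psi .
\]
By Lemma \ref{l:stop}(c) and Caccioppoli's inequality, $|\nabla v|^2$ has bounded mean on each ball $B(\Psi(\x),2^kr)$ with $2^kr<4n$. Splitting the second integral into dyadic annuli shows that it is $O(\osc^*)$.

\emph{The left side.} Let $P\in\cF$. For $\y\in P$ we have $\ell(P)\lesssim\fd(\y)\le r+\|\y-\x\|$. So $w_r(\cdot-\x)$ is roughly constant on $P$, and the Lipschitz constant of $(\Xi\phi)\circ\Psi$ on $P$ is $\lesssim r^{-1}\inf_Pw_r(\cdot-\x)$. By Lemma \ref{l:stop}(a) and $h\lesssim\fd$, replacing $\mu$ by $g\,d\y$ costs $C\gamma\,(w_r*\fd)(\x)/r$. Removing $\Xi$ then costs $O(r)$. Taylor's formula in $z_0$ gives
\[
\int(\phi\circ\Psi)\,g\,d\y=\int r^{-d}\Phi(0,\z)\,g\,d\y+\int\zeta_r(\y-\x)\,\frac{\psi-l}r\,g\,d\y+O(b_\psi^2).
\]
Since $\Phi(0,\cdot)$ has mean zero and is reproduced by $\zeta'$, the first term is $O(w_r*|\zeta'_r*(g-1)|(\x))$. Since $\zeta$ annihilates affine functions, the second equals $\zeta_r*\psi(\x)/r+O(\gamma b_\psi)$. Inserting these estimates in \eqref{ident} proves the lemma.
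\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sq}]
We first note that
\begin{equation}\label{marc}
\iint_\cR\frac{w_r*\fd^2}{r^2}\,\frac{d\x\,dr}r\lesssim1 .
\end{equation}
Indeed, fix $\y$ and let $I(\y)=\iint_\cR w_r(\x-\y)r^{-3}\,d\x\,dr$. The scales $r\ge\fd(\y)/2$ contribute $O(\fd(\y)^{-2})$. So do the smaller scales, because for them $\|\x-\y\|\ge\fd(\y)/2$. Thus $\fd^2I$ is bounded, and it is $O(\|\y\|^{-d-8})$ at infinity.

Apply \eqref{dor} to $\psi_1$, \eqref{marc} to $\psi_2$, and the bound $b_{\psi_3}=o(1)\,r$. By \eqref{parts},
\[
\iint_\cR b_\psi^2\,\frac{d\x\,dr}r\lesssim\mathcal E+\theta^2+o(1).
\]
Next, square Lemma \ref{l:point} and integrate over $\cR$. By Plancherel's theorem, the second term contributes $O(\|g-1\|_2^2)=O(\gamma^2)$. Using \eqref{marc} and Lemma \ref{l:stop}(c) for the others, we get
\[
\mathcal E\lesssim\theta^2(\mathcal E+\theta^2)+\gamma^2+o(1).
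\]
The whole argument is unchanged if $\fd$ is replaced by $\fd+\iota$ with $0<\iota<1$, and then $\mathcal E$ is finite. Absorb the term $\theta^2\mathcal E$ and let $\iota\to0$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

It remains to contradict the badness of our sequence.

\subsection{Step 1: Rule (S4) rarely applies}
Let $P\in\cF$ satisfy (S4). Write $\ell=\ell(P)$, and let $\x\in P\cap F_0$. Some $\x'\in\overline P$ has an apex $\xi$ with $\ell<\|\x'-\pi\xi\|\le2\ell$. Then
\[
\psi(\pi\xi)-\psi(\x')\ge\xi_0-\psi(\x')>\theta\ell .
\]
Since $\psi$ is $\theta$-Lipschitz, its mean oscillation on $B=B(\x,4n\ell)$ is at least $c_n\theta\ell$. On $B$ we have $\fd\le c_2(1+4n)\ell$. We fix $c_2=c_2(n)$ so small that, by \eqref{parts}, $|\psi_2|\le c_n\theta\ell/8$ there. The oscillation of $\psi_3$ on $B$ is $o(1)\ell$. So $\psi_1$ has mean oscillation $\gtrsim\theta\ell$ on $B$, and
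\[
\theta\lesssim b_{\psi_1}(\x,r)+|p_r*\nabla\psi_1(\x)|,\qquad4n\ell\le r\le8n\ell .
\]
Consequently $\theta^2\lesssim\int_0^\infty b_{\psi_1}(\x,r)^2\,dr/r+\cM(\nabla\psi_1)(\x)^2$. By \eqref{dor}, \eqref{parts} and Proposition \ref{p:sq}, the set of such $\x$ has measure $\lesssim\mathcal E/\theta^2\lesssim\theta$.

Now fix $\theta$ so that this measure is at most $1/10$. Let $F$ be the part of $F_0$ lying outside the cubes of $\cF$ that satisfy (S3) or (S4). By Lemma \ref{l:stop}(b), $|F|\ge1/2$.

\subsection{Step 2: Using the maximality of $\lambda^*$}
We claim that there is $N$ such that, for all large $j$ and every $P\in\cF$ satisfying (S1) or (S2), the set
\[
E_P=\{\xi\in\Delta(\Psi(\x_P),N\ell(P)):J(\xi,\ell(P))\le N\}
\]
has measure at least $|P|/N$. For (S2) this is clear, since $J(\xi,\ell(P))=0$ when $\fh(\xi)\ge\ell(P)$.

Suppose the claim fails for (S1). Then there are $N\to\infty$, $j\to\infty$, and cubes $P$ violating it. Rescale by $\ell(P)$ about a point of $\Delta_P$. The rescaled configurations form a bad sequence, so a subsequence converges to some $(S,U,A)\in\cW$.

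We may assume that the rescaled $\psi$, $P$ and $P'$ converge, where $P'$ is the subcube in (S1). The rescaled functions $\lambda^*v$ are bounded by $u$, so they are locally bounded and equicontinuous. We may assume that they converge to a function $V\le U$. The limit domain misses $S$. Since $\rho\le2\ell(P)$ on $\overline P$, every point of the closed limit cube $P'$ has an apex in $S$. Weak convergence and Lemma \ref{l:max} now give
\[
\lambda^*(1+\theta^{3/2})|P'|\le\mu_V(P')\le\lambda^*\sqrt{1+\theta^2}\,|P'|,
\]
which is false. This proves the claim.

Let $F_\infty=F\setminus\bigcup\cF$. On this set $\rho=0$, so $\Psi(F_\infty)\subset\Sigma$. Let $E$ be the union of $\Psi(F_\infty)$ and the sets $E_P$, over the $P\in\cF$ that meet $F$. For large $j$, $E\subset\Delta(0,2n)$. Vitali's lemma, applied to the balls $B(\Psi(\x_P),N\ell(P))$, and the bound $|F|\ge1/2$ give $\sigma(E)\gtrsim1$.

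For $\xi\in\Sigma$, put
\[
e(\xi)=|\xi_0-\psi(\pi\xi)|,\qquad\kappa(\xi)=2\fd(\pi\xi)+2e(\xi).
\]
Then $\kappa=0$ on $\Psi(F_\infty)$, and $\kappa\lesssim N\ell(P)$ on each of these $E_P$. Hence
\begin{equation}\label{small}
J(\xi,\kappa(\xi))\lesssim1,\qquad\xi\in E .
\end{equation}

\subsection{Step 3: From the envelope to $\Sigma$}
Let $\kappa(\xi)<r<\gamma$ and $\x\in B(\pi\xi,r)$, so that $(\x,r)\in\cR$. The function $f=|\psi-l_{\x,r}|$ is $1$-Lipschitz, and $f\lesssim r$ on $B(\x,2r)$. A point $\xi'\in\Delta(\xi,r)$ is within $e(\xi')+f(\pi\xi')$ of the graph of $l_{\x,r}$, and $e(\xi')\le3r$. For $s>0$,
\[
\sigma\{\xi'\in\Delta(\xi,r):e(\xi')\le s<f(\pi\xi')\}\lesssim|\{\y\in B(\x,Cr):f(\y)>s/2\}| .
\]
To see this, take a maximal $s$-separated subset of the projection of the set on the left, and use the upper ADR bound. Integrating against $s\,ds$ gives
\[
\beta(\xi,r)^2\lesssim b_\psi(\x,r)^2+r^{-d-2}\int_{\Delta(\xi,r)}e^2\,1_{\{e\le3r\}}\,d\sigma .
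\]
Average in $\x$, and integrate in $r$ and $\xi$. For given $(\x,r)$, the admissible $\xi$ lie in $B(\Psi(\x),3r)$. Fubini's theorem and Proposition \ref{p:sq} yield
\[
\int_{\Delta(0,2n)}\int_{\kappa(\xi)<r<\gamma}\beta(\xi,r)^2\,\frac{dr}r\,d\sigma
\lesssim\iint_\cR b_\psi^2\,\frac{d\x\,dr}r+\sigma(\Delta(0,2n+1))\lesssim1 .
\]
Together with \eqref{small} and Chebyshev's inequality, this shows that $J(\xi,1)\le C$ on half of $E$. Neither $C$ nor the lower bound for $\sigma(E)$ depends on $j$. So the sequence is not bad. This contradiction proves Proposition \ref{p:local} and Theorem \ref{t:main}.\qed

\section{Proof of Theorem \ref{t:char}}\label{s:char}

We have shown that \eqref{A} implies parabolic uniform rectifiability. By Lemma \ref{l:equiv}, two implications remain. For a parabolic uniformly rectifiable $\Sigma$, we must show that \eqref{A} implies the weak local John condition, and that this condition implies \eqref{Astar}.

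Both use the bilateral corona decomposition of \cite{BHHLN}. For each small $\eta>0$, the dyadic cubes split into \emph{bad} cubes and disjoint \emph{trees} $\bS$ with the following properties. Each tree has a top $Q(\bS)$, and contains all cubes between any of its members and the top. The bad cubes and the tops pack. For each tree there is, in suitable spatial coordinates, a regular $\eta$-Lipschitz function $\psi$ with uniform constants. For every $Q\in\bS$,
\begin{equation}\label{corona}
\text{\parbox{0.8\textwidth}{in $B(\xi_Q,\ell(Q)/\eta)$, each point of $\Sigma$ is within $\eta\ell(Q)$ of the graph of $\psi$, and each point of the graph is within $\eta\ell(Q)$ of $\Sigma$.}}
\end{equation}

\subsection{Necessity of the weak local John condition}
Assume \eqref{A}. Only the ellipticity of $A$ is used here. Fix a small absolute $\eta$, and let
\[
W_Q=\{\Y:\ \ell(Q)\le\delta(\Y)\le4\ell(Q),\ \|\Y-\xi_Q\|\le8\ell(Q)\}.
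\]
The interiors of these compact sets form a locally finite cover of the complement of $\Sigma$. Call $Q$ a \emph{gate} if it is bad, or if $W_Q$ meets $W_{Q'}$ for some $Q'$ outside the tree of $Q$.

The gates pack. Indeed, in the second case some bad or top cube $Q''$ contains exactly one of $Q$ and $Q'$. So either $Q$ is a neighbor of $Q''$ of comparable size, or $Q$ is within $C\ell(Q)$ of both $Q''$ and its complement. By the small boundary property, the cubes $Q$ attached in this way to $Q''$ have total measure $\lesssim\sigma(Q'')$. When summing inside a cube $Q_0$, any $Q''$ larger than $Q_0$ may be replaced by $Q_0$.

Let $Q\in\bS$ and $\Y\in W_Q$. By \eqref{corona}, $|y_0-\psi(\y)|\ge\delta(\Y)/2$. Suppose $\Y$ is above the graph, and define
\[
\mathcal C(\Y)=\{\Y':\ \|\y'-\y\|-\delta(\Y)/4\le y_0'-y_0\le10^3\ell(Q(\bS))\}.
\]
Applying \eqref{corona} to the ancestors of $Q$ in $\bS$ gives
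\begin{equation}\label{cone}
\delta(\Y')\gtrsim\delta(\Y)+\|\Y'-\Y\|,\qquad\Y'\in\mathcal C(\Y).
\end{equation}
This persists for limits of such points $\Y$, including limits on $\Sigma$.

Fix $\X\in\Omega$ with $\delta(\X)=1$, and declare one cube with $\X\in W_Q$ to be a gate as well. By Lemma \ref{l:basic}(a), the path stays in a fixed ball $B(\X,K_0)$ until time $T$ with probability at least $3/4$. By \eqref{A}, $k=d\omega^\X/d\sigma$ is bounded in $L^q(\Delta(\X,C))$ for some $q>1$. Summing over the gates whose regions meet $B(\X,K_0)$, Lemma \ref{l:basic}(b) and the packing property give
\[
\sum_Q\mathbb P^\X(\text{the path meets }W_Q\text{ before }T)\lesssim\sum_Q\omega^\X(\Delta(\xi_Q,C\ell(Q)))\lesssim\|k\|_{L^q(\Delta(\X,C))}\lesssim1 .
\]

Suppose the path first meets $W_Q$ at time $s_Q<T$, and write $\ell=\ell(Q)$. Call the visit \emph{tame} if two conditions hold. First, the path then stays within $K\ell$ of $\X_{s_Q}$ until time $T$. Second, $X_s$ moves by at most $\ell/100$ on every subinterval of $[s_Q,s_Q+2K^2\ell^2]$ of length $\ell^2/K^2$. By Lemma \ref{l:basic}(a) and \eqref{gauss}, the conditional probability that the visit is not tame is $\lesssim K^{-c}+K^4e^{-cK^2}$. So for a large fixed $K\ge100$, with probability at least $1/2$ all visits to gates are tame.

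We claim that for such a path, $\xi=\X_T$ is accessible from $\X$ with a constant depending only on $K$. By \eqref{A}, this proves the weak local John condition.

Put $s_0=0$. Given $s_i<T$, with $\X_{s_i}$ in the region of a gate of side $\ell_i$, let $s_i'=s_i+\ell_i^2/K^2$. Let $s_{i+1}$ be the first time in $[s_i',T)$ at which the path is in the region of a gate, or $T$ if there is no such time. Write $\rho_i=(T-s_i)^{1/2}$. Tameness gives $s_i'<T$, and
\[
\rho_i\approx\rho_i-\rho_{i+1}\approx\|\X_{s_i}-\X_{s_{i+1}}\|\approx\ell_i,\qquad\|\X_{s_i}-\X_{s_i'}\|\le\ell_i/100 .
\]
In particular, either the sequence stops or $\rho_i\to0$. It suffices to join $\X_{s_{i+1}}$ to $\X_{s_i}$ by a curve $(Y(\rho),t(\xi)+\rho^2)$, $\rho_{i+1}\le\rho\le\rho_i$, with $|Y'|\lesssim1$ and $\delta\gtrsim\rho$.

Let $Y^0(\rho)$ interpolate the spatial endpoints linearly. If $s_{i+1}=s_i'$, take $Y=Y^0$. Otherwise the path avoids the regions of all gates on $[s_i',s_{i+1})$. By connectedness it stays in the regions of a single tree $\bS$, and on one side of its graph, say above. Thus \eqref{cone} holds for $\Y=\X_{s_i'}$ and for $\Y=\X_{s_{i+1}}$. Put $H=10\|\X_{s_i}-\X_{s_{i+1}}\|$ and
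\[
Y(\rho)=Y^0(\rho)+e_0\min\{H,\ K'(\rho-\rho_{i+1}),\ K'(\rho_i-\rho)\}.
\]
Since $\rho_{i+1}\lesssim\delta(\X_{s_{i+1}})$, the time offsets satisfy
\begin{align*}
(\rho^2-\rho_{i+1}^2)^{1/2}&\le C(\rho-\rho_{i+1})+\delta(\X_{s_{i+1}})/100,\\
(\rho_i^2-\rho^2)^{1/2}&\le C(\rho_i-\rho)+\ell_i/100 .
\end{align*}
Take $K'$ large. Then the curve lies in $\mathcal C(\X_{s_i'})$ when the minimum is its third entry, and in $\mathcal C(\X_{s_{i+1}})$ otherwise. In each case \eqref{cone} gives $\delta\gtrsim\rho$. This proves the claim.

\subsection{A lower bound for solutions on a tree}
Now assume (iii), with constant $K$. We reverse time, so that the Green function in its second variable solves a forward equation, which we still write as $Lu=0$. Harnack's inequality then bounds later values from below by earlier ones.

Let $\kappa=\kappa(n,\Lambda)$ be small, and take $\eta$ small depending on $K$ and $\kappa$. By \eqref{dkp}, the cubes with $\int_{B(\xi_Q,\ell(Q)/\eta)}\alpha^2>\eta^2\ell(Q)^{n+2}$ pack. We declare them bad, and split the trees accordingly. For a tree $\bS$, put $H=100K\ell(Q(\bS))$ and
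\begin{align*}
\mathcal T^\pm&=\{\Y:\ \|\y-\pi\xi_{Q(\bS)}\|\le10H/\kappa,\ \ H/2\le\pm(y_0-\psi(\y))\le4H\},\\
W^\pm_Q&=\{\Y\in B(\xi_Q,2K\ell(Q)):\ \pm(y_0-\psi(\y))\ge\ell(Q)/(4K)\}.
\end{align*}

\begin{lemma}\label{l:log}
For every $\eps>0$ there is $c>0$ with the following property. Let $u\ge0$ solve $Lu=0$ in $B(\xi_{Q(\bS)},\ell(Q(\bS))/\eta)\setminus\Sigma$, with $u\ge H$ on $\mathcal T^+$. Then the cubes $Q\in\bS$ with $\inf_{W_Q^+}u<c\,\ell(Q)$ have a union of measure at most $\eps H^d$. The same holds on the lower side.
\end{lemma}

\begin{proof}
Consider finitely many such cubes. By Vitali's lemma and \eqref{corona}, we may select cubes $Q_i$ among them with two properties. With $\x_i=\pi\xi_{Q_i}$ and $\ell_i=10K\ell(Q_i)$, the balls $B(\x_i,2\ell_i)$ are disjoint, and $\sum\ell_i^d$ controls the measure of the union. We must show that this sum is small. Put
\[
\fd(\y)=\kappa\min_i\big(\ell_i^4+|y-x_i|^4+(t(\y)-t(\x_i))^2\big)^{1/4}.
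\]
Then $|\nabla\fd|+\fd|\partial_t\fd|\lesssim\kappa$ almost everywhere, and $\fd\approx\kappa\ell_i$ on $B(\x_i,\ell_i)$.

Above the graph, define $z(\Y)>0$ by $y_0=z+p_z*\psi(\y)$. This is the usual Dahlberg--Kenig--Stein change of variables \cite{HL}. Since $p_z$ reproduces affine functions, implicit differentiation gives
\begin{equation}\label{dks}
\begin{gathered}
z\approx y_0-\psi(\y),\qquad|\nabla z-e_0|\lesssim\eta,\\
z^{k-1}|\partial^kz|\lesssim\beta_\psi(\y,z)\lesssim\eta\quad(k\ge2).
\end{gathered}
\end{equation}
Let $\mathcal D=\{\fd<z<H\}$. Each point of this bounded set is at distance $\lesssim z/\kappa$ from an ancestor in $\bS$ of some $Q_i$, whose side is comparable to $z$ with constants depending on $K$ and $\kappa$. For small $\eta$, it follows from \eqref{corona} and \eqref{smooth} that $\delta\approx z$ in $\mathcal D$, and that $z^k|\partial^k\tilde A|$ is as small as we wish there for $k=1,2$.

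We now build an approximate solution $\varrho$. Define
\[
a=\tilde A\nabla z\cdot\nabla z,\qquad\Theta=\frac{z^2}{2a},\qquad\varrho=\partial_0\Theta,\qquad\mathbf b=\frac{\partial_0z}a\,\tilde A\nabla z .
\]
Since $(\mathbf b-e_0)\cdot\nabla z=0$, the antisymmetric matrix
\[
\mathsf C=\big((\mathbf b-e_0)\otimes e_0-e_0\otimes(\mathbf b-e_0)\big)/\partial_0z
\]
satisfies $\mathsf C\nabla z=\mathbf b-e_0$. Let $\V=(1+\partial_t\Theta)e_0+\dv(z\mathsf C)$, the divergence being taken by rows. Then $\dv\V=\partial_t\varrho$ exactly.

By \eqref{smooth} and \eqref{dks}, $\varrho\approx z$. Both $\V$ and $\tilde A\nabla\varrho$ differ from $\mathbf b$ by errors that are uniformly small and are $O(\alpha+\beta_\psi(\y,z))$. So \eqref{dkp} and the regularity of $\psi$ give
\begin{equation}\label{err}
\int_{\mathcal D}\frac{|A\nabla\varrho-\V|^2}{z}\lesssim H^d .
\end{equation}

Multiplying $u$ by a fixed constant and adding an arbitrarily small one, we may assume that $u>0$, and that $u\ge\varrho$ in $\mathcal D$ near $\{z=H\}$. Let
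\[
q=\min(u/\varrho,1),\qquad f=-\log q,\qquad f_1=f+q-1\in[0,f].
\]
Let $\chi=\chi_0(z/\fd)$, where $\chi_0$ is smooth and increases from $0$ to $1$ on $[1,2]$. Test the equation in $\mathcal D$ with $\chi^2(1-1/q)$, using Steklov averages in time. We have
\begin{align*}
(1-1/q)\,\partial_tu&=\partial_t(\varrho f_1)-f\dv\V,\\
A\nabla u\cdot\nabla(1-1/q)&=\varrho\,A\nabla f\cdot\nabla f-A\nabla\varrho\cdot\nabla f,
\end{align*}
and $|(1-1/q)\nabla u|\lesssim1+\varrho|\nabla f|$. Integration by parts gives
\begin{multline*}
\int_{\mathcal D}\big(\chi^2\varrho\,A\nabla f\cdot\nabla f+f\,\V\cdot\nabla\chi^2-\varrho f_1\,\partial_t\chi^2\big)\\
\lesssim\int_{\mathcal D}\big(\chi^2|A\nabla\varrho-\V||\nabla f|+(1+\varrho|\nabla f|)\chi|\nabla\chi|\big).
\end{multline*}
Since $\mathbf b\cdot\nabla z=\partial_0z$, for small $\kappa$ and $\eta$ we have
\[
\V\cdot\nabla(z/\fd)-\varrho\,|\partial_t(z/\fd)|\ge\frac1{2\fd}\qquad\text{where }\fd\le z\le2\fd .
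\]
Absorbing the terms containing $\nabla f$ and using \eqref{err}, we obtain
\[
\int_{\mathcal D}f\,\frac{(\chi_0^2)'(z/\fd)}{\fd}\lesssim H^d .
\]

Consider the points with $\y\in B(\x_i,\ell_i)$, $t(\y)\le t(\x_i)-\ell_i^2/2$ and $\fd<z<2\fd$. They precede all of $W^+_{Q_i}$. By \eqref{corona}, they are joined to each point of it by a Harnack chain of bounded length above the graph. So $u\lesssim c\,\ell_i$ at these points, and $f\ge\log(1/c)-C$ there. Therefore $(\log(1/c)-C)\sum\ell_i^d\lesssim H^d$.
\end{proof}

\subsection{Sufficiency}
Fix $\X$ with $\delta(\X)=1$, and let $u$ be the Green function with pole $\X$. Let $F\subset\Delta(\X,2K^2)$ be the set of $K$-accessible points, so that $\sigma(F)\ge1/K$. For $\xi\in F$, let $\Y_\xi$ be a curve as in the definition; in reversed time, $t(\Y_\xi(s))=t(\xi)-s^2$. For dyadic $s\le1/(4K)$ put $U_\xi(s)=u(\Y_\xi(s))/s$. Harnack's inequality along the curve gives $U_\xi(s/2)\gtrsim U_\xi(s)$. Together with the Gaussian lower bound near the pole, it also gives $U_\xi(s)\gtrsim1$ for $s\approx1$.

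Keep only the cubes near $F$ with side below a small constant, and split the trees at that generation. For a tree $\bS$, let $s_\bS$ be the dyadic number in $[20H/\kappa,40H/\kappa)$. Suppose $\xi\in F\cap Q$ with $Q\in\bS$. By \eqref{corona}, for $\ell(Q)\le s\le s_\bS$ the point $\Y_\xi(s)$ is at vertical distance at least $s/(2K)$ from the graph. So it stays on one side, say above, and $\Y_\xi(\ell(Q))\in W_Q^+$. The point $\Y_\xi(s_\bS)$ precedes $\mathcal T^+$, so Harnack's inequality gives $\inf_{\mathcal T^+}u\gtrsim H\,U_\xi(s_\bS)$.

Apply Lemma \ref{l:log} on each side to $Hu/\inf_{\mathcal T^\pm}u$, whenever this infimum is positive. We obtain a set $E_\bS$ of measure at most $2\eps H^d$ such that
\[
U_\xi(\ell(Q))\ge c(\eps)\,U_\xi(s_\bS),\qquad Q\in\bS,\ \xi\in(F\cap Q)\setminus E_\bS .
\]

The tops pack, so for small $\eps$ the sets $E_\bS$ cover at most a quarter of $F$. For large $N$, the points lying in more than $N$ bad or top cubes cover at most another quarter. Let $F'$ be the rest of $F$. For $\xi\in F'$, the infimum of $U_\xi$ over the preceding scales loses a bounded factor at each bad cube, and on each whole tree. Hence $U_\xi(s)\gtrsim1$ for all small dyadic $s$.

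By Lemma \ref{l:basic}(c), $\omega^\X(\Delta(\xi,r))\gtrsim r^d$ for $\xi\in F'$ and small $r$. By Vitali's lemma, $\omega^\X\gtrsim\sigma$ on $F'$. Since $\sigma(F')\ge1/(2K)$, condition \eqref{Astar} follows. This completes the proof of Theorem \ref{t:char}.\qed

\appendix
\section{Proof of Proposition \ref{p:sharp}}

As in \cite{DM}, we choose the solution first and the coefficients afterwards. For small $\eta$, let
\[
\psi(x,t)=\eta\sum_{k\ge1}k^{-1/2}2^{-k}\cos(4^kt).
\]
Splitting the sum at $2^k\approx1/r$ shows that $\psi$ is $C\eta$-Lipschitz, and that
\[
\beta_\psi(\x,r)\lesssim\eta\,\epsilon(r),\qquad\epsilon(r):=\min\{(\log(e+1/r))^{-1/2},\,1/r\}.
\]
By orthogonality, the mean of $\beta_\psi(\cdot,r)^2$ over a period is $\gtrsim\eta^2/k$ when $r\approx2^{-k}$. So $\psi$ is not regular.

Let $z=z(x_0,t)$ be as in \eqref{dks}, and put
\[
\Theta=z^2/2,\qquad\varrho=\partial_0\Theta,\qquad a=\frac{1-\partial_t\Theta}{\partial_0\varrho},\qquad A=aI .
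\]
Then $\varrho\approx\delta$ and $\partial_t\varrho+\dv A\nabla\varrho=0$. By \eqref{dks}, $|a-1|\lesssim\eta\,\epsilon(\delta)$. Thus $A$ is elliptic and $\alpha\lesssim\epsilon(\delta)$. Since $\int_0^\infty\epsilon(r)^q\,dr/r<\infty$ for $q>2$, the Carleson condition holds for each such $q$.

Finally, let $\delta(\X)=1$. Take a ball $B$ of unit radius, centered on $\Sigma$, that lies a large fixed distance before $\X$ in time. The boundary comparison principle for symmetric operators in Lip(1,1/2) domains \cite{N} bounds the ratio of two positive adjoint solutions vanishing on $\Sigma$ by the ratio of their values at suitable corkscrew points. It gives $G(\X,\cdot)\gtrsim\varrho\approx\delta$ in $\Omega\cap B$. By Lemma \ref{l:basic}(c), $\omega^\X\gtrsim\sigma$ on $\Sigma\cap B$. The same argument applies at every scale, so \eqref{Astar} holds, and Lemma \ref{l:equiv} gives (i).\qed

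\end{document}
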